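\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\title{The Rank Filtration on the Cyclic Homology of Smooth Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\para}{\par\medskip\noindent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Surj}{Surj}

\begin{document}

\begin{abstract}
We prove the conjecture of Loday and Quillen that, for a smooth commutative algebra $A$ in characteristic zero, the filtration of cyclic homology coming from the Lie algebras $\gl_r(A)$ is the filtration by Hodge weight. More generally, for any reductive Lie algebra $\fg$ we construct the primitive classes in $H_*(\fg\otimes A)$ predicted by Feigin and Loday. We also show that the accompanying vanishing conjecture fails for singular algebras.
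\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $A$ be a commutative algebra with unit over a field $k$ of characteristic zero, and let $\gl(A)$ be the union of the Lie algebras $\gl_r(A)$ of $r\times r$ matrices. The homology of a Lie algebra (over $k$, with trivial coefficients) is a coalgebra, and we write $\Prim$ for its space of primitive elements. By the theorem of Loday and Quillen \cite{LQ} and Tsygan \cite{Tsy}, for $n\geq 1$ the trace map gives an isomorphism onto cyclic homology,
\[
\tr\colon \Prim H_n(\gl(A)) \longrightarrow HC_{n-1}(A).
\]
Recording the size of the matrices needed to produce a class defines the \emph{rank filtration}
\[
F_rHC_{n-1}(A)=\tr\bigl(\Prim H_n(\gl(A))\cap \im H_n(\gl_r(A))\bigr).
\]
Cyclic homology also has a Hodge decomposition $HC_{n-1}(A)=\bigoplus_{i=0}^{n-1}HC_{n-1}^{(i)}(A)$ (see Section 4.6 of \cite{Lod}), and we write $z^{(i)}$ for the components of a class $z$. When $A$ is smooth, the summands are given by differential forms and algebraic de Rham cohomology:
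\begin{equation}\label{smooth}
HC^{(i)}_{n-1}(A)=
\begin{cases}
\Omega^i_A/d\Omega_A^{i-1} & \text{if } i=n-1,\\
H_{\dR}^{2i-n+1}(A) & \text{if } i<n-1,
\end{cases}
\end{equation}
see Theorem 2.9 of \cite{LQ} and Theorem 4.6.10 of \cite{Lod}.
\para
At the end of their 1984 paper, Loday and Quillen conjectured that for smooth $A$ the rank filtration is the one determined by Equation \ref{smooth}. In our notation, the statement is
\begin{equation}\label{conj}
F_rHC_{n-1}(A)=\bigoplus_{i<r}HC_{n-1}^{(i)}(A).
\end{equation}
This is the additive analogue of the rank conjecture in algebraic $K$-theory. It forces $F_rHC_{n-1}(A)=0$ for $n\geq 2r$, and they proposed that vanishing of this kind should hold for every commutative algebra.
\para
The stability theorem of Loday and Quillen (Theorem 6.9 of \cite{LQ}) determines the last step of the filtration: $F_n$ is all of $HC_{n-1}(A)$, and $F_n/F_{n-1}=\Omega_A^{n-1}/d\Omega_A^{n-2}$. The other steps involve unstable homology, about which much less is known. Feigin and Loday suggested that for a reductive Lie algebra $\fg$ with exponents $m_1,\ldots,m_\ell$, the cohomology of $\fg\otimes A$ is freely generated by the duals of the spaces $HC^{(m_\alpha)}_{*-1}(A)$ (see 1.3 of \cite{FGT}). This holds for truncated polynomial algebras in one variable and for smooth affine curves, but Teleman showed that it is false in general; see \cite{FGT} and \cite{Tel}. The inclusion $\subseteq$ in Equation \ref{conj} can be deduced from the work of Loday and Procesi \cite{LP} on $\lambda$-operations. The difficulty is the opposite inclusion, which requires cycles made of $r\times r$ matrices in degrees as large as $2r-1$.
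\para
In Theorem \ref{main} we prove Equation \ref{conj} for smooth algebras of every dimension, and more generally for all regular Noetherian $k$-algebras, including all field extensions of $k$. We deduce it from Theorem \ref{lifting}, which gives a surjection
\[
\Prim H_n(\fg\otimes A)\longrightarrow \bigoplus_{\alpha=1}^{\ell}HC_{n-1}^{(m_\alpha)}(A)
\]
for every complex reductive $\fg$ and every smooth $\CC$-algebra $A$. Thus the generators proposed by Feigin and Loday are linearly independent modulo decomposable classes (we make no claim that they generate). Finally, Theorem \ref{singular} disproves the vanishing conjecture for general commutative algebras: $F_rHC_{n-1}(A)$ can be nonzero for $n$ as large as $r(r+1)/2$.
\para
The cycles are constructed using functors on the category $\mathcal{F}$ of finite sets (see Section 6.4 of \cite{Lod}, and \cite{WG}). We use a technique of Ryba \cite{Ryb}, who treated the Chevalley--Eilenberg complexes of the direct powers of a free Lie algebra as one complex of $\cF$-modules and computed its cohomology by the K\"{u}nneth theorem. Here the same computation for $\fg^{\oplus l}$ handles the algebras $\CC^l$. We pass from these to a smooth variety $X$ through the loci in $X^n$ with at most $l$ distinct coordinates. These loci underlie the diagonal filtration of Gelfand and Fuks \cite{GF}, which Hennion and Kapranov \cite{HK} developed for algebraic varieties. For smooth manifolds, the relation between current algebras and the topology of mapping groups is discussed in Section 4.11 of \cite{PS}.

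\section{The Comparison Map}\label{sec2}
\noindent
Until Section \ref{sec5} the ground field is $\CC$. The Lie algebra $\fg$ and its representations are always finite dimensional.
\para
From now on $\cF$ denotes the category of nonempty finite sets and all maps between them. An $\cF$-module $M$ is a functor from $\cF$ to vector spaces, and $M(n)$ is its value on $[n]=\{1,\ldots,n\}$. A commutative algebra $A$ gives an $\cF$-module $A^{\otimes}\colon S\mapsto A^{\otimes S}$, where a map of sets multiplies the tensor factors in each fibre. A vector space $V$ gives a constant module $\underline{V}$. Since $[1]$ is a terminal object, there is a natural map $M\to\underline{M(1)}$. We put $J_l=(\CC^l)^{\otimes}$, so that $J_l(S)$ is the space of functions on the set of maps $S\to[l]$.
\para
The Chevalley--Eilenberg complex of $\fg\otimes A$ (in positive degrees), Connes' complex, and the total complex of the $(b,B)$-bicomplex are obtained by putting $M=A^\otimes$ in
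\[
C_n(\fg;M)=(\fg^{\otimes n}\otimes M(n)\otimes\sgn)_{S_n},\qquad
C^\lambda_{n-1}(M)=M(n)/(1-t),\qquad
\cB_{n-1}(M)=\bigoplus_{0\leq s<n/2}M(n-2s).
\]
Here $n\geq 1$ and $t$ is the signed cyclic rotation. For a representation $\rho$ of $\fg$, the trace map $C_n(\fg;A^\otimes)\to C^\lambda_{n-1}(A^\otimes)$ is the chain map
\begin{equation}\label{trace}
\tr_\rho\bigl((x_1\otimes a_1)\wedge\cdots\wedge(x_n\otimes a_n)\bigr)
=\frac1n\sum_{\sigma\in S_n}\sgn(\sigma)\Tr\bigl(\rho(x_{\sigma(1)})\cdots\rho(x_{\sigma(n)})\bigr)\,
a_{\sigma(1)}\otimes\cdots\otimes a_{\sigma(n)}.
\end{equation}
We omit $\rho$ when it is the defining representation of $\gl_r$. The formulas for the differentials and for $\tr_\rho$ only permute factors, multiply them, or insert $1$, so they make sense for any $\cF$-module. The identities between them remain true, because $\hom(M,J_l)=M(l)^*$, and hence every $M$ embeds in a product of modules $J_l$. As for any cyclic module in characteristic zero, projection to the summand $s=0$ is a quasi-isomorphism $\cB(M)\to C^\lambda(M)$ (Sections 2.1 and 2.5 of \cite{Lod}).
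\para
If $M$ is a cochain complex of $\cF$-modules, we apply these functors termwise and form total complexes using \emph{direct sums}, with $C_n(\fg;M^q)$ in degree $n-q$. All three functors then preserve quasi-isomorphisms. Indeed, each $C_n(\fg;-)$ is exact, so if $M$ is acyclic then so is each subcomplex $C_{\leq n}(\fg;M)$, and so is their union; the other two cases are the same. In particular, truncating $M$ shows that $\cB(M)\to C^\lambda(M)$ is a quasi-isomorphism whenever $M$ has finitely many nonzero cohomology modules. We write $H_*(\fg;M)$ and $HC_*(M)$ for the homology groups.
\para
Let $\Delta,\iota_1,\iota_2\colon\fg\to\fg\oplus\fg$ be the diagonal and the two inclusions. We call $y\in H_*(\fg;M)$ \emph{primitive} if $\Delta_*y=\iota_{1*}y+\iota_{2*}y$. For $M=A^\otimes$ this is the usual notion, by the K\"{u}nneth theorem.
\para
Now suppose that $\phi_1,\ldots,\phi_\ell$ are cocycles of odd degree on $\fg$ whose classes freely generate $H^*(\fg)$ as an exterior algebra. Let $P$ be the graded vector space with basis $e_1,\ldots,e_\ell$, where $\deg e_\alpha=\deg\phi_\alpha$, and let $\phi=\sum_\alpha\phi_\alpha e_\alpha\colon\bigwedge\fg\to P$. We define $\varepsilon\colon\bigwedge(\fg\otimes A)\to\bigwedge(P\otimes A)$ by
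\[
\varepsilon\bigl((x_1\otimes a_1)\wedge\cdots\wedge(x_n\otimes a_n)\bigr)
=\sum_{\{L_1,\ldots,L_s\}}\pm\,\bigl(\phi(x_{L_1})\otimes a_{L_1}\bigr)\wedge\cdots\wedge\bigl(\phi(x_{L_s})\otimes a_{L_s}\bigr).
\]
The sum is over set partitions of $[n]$. For a block $L$, we write $x_L$ for the wedge product in increasing order and $a_L$ for the product in $A$, and the sign is that of the permutation listing $L_1,\ldots,L_s$. This is the map of coalgebras determined by its component with $s=1$. That component vanishes on boundaries because the $\phi_\alpha$ are cocycles. As the differential is a coderivation, $\varepsilon$ is a chain map to a complex with zero differential. The same formula therefore defines a natural chain map
\[
\varepsilon\colon C(\fg;M)\longrightarrow E(P;M)=\bigoplus_{s\geq1}(P^{\otimes s}\otimes M(s)\otimes\sgn)_{S_s}
\]
for any complex $M$, where the differential of $E(P;M)$ comes from $M$ alone.
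\para
We say that $M$ is \emph{good} if it has finitely many nonzero cohomology modules and $\varepsilon$ is a quasi-isomorphism for every pair $(\fg,\phi)$ as above. This property is preserved by quasi-isomorphisms, shifts, finite direct sums and direct summands. If two terms of a short exact sequence of complexes are good, so is the third. By induction on canonical truncations, a complex is good provided that its cohomology modules are good and almost all zero.

\begin{proposition}\label{kunneth}
Let $\Sigma_l\subseteq J_l$ be the submodule of functions supported on surjections. For any finite dimensional representation $U$ of $S_l$, the $\cF$-module $(\Sigma_l\otimes U)^{S_l}$ is good.
\end{proposition}
\begin{proof}
We have $\fg\otimes\CC^l=\fg^{\oplus l}$. For $M=J_l$, the transpose of $\varepsilon$ is the positive degree part of the $l$-th tensor power of the quasi-isomorphism $\bigwedge P^*\to\bigwedge\fg^*$ given by the $\phi_\alpha$. So $J_l$ is good by the K\"{u}nneth theorem.

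Filter $J_l$ by the submodules of functions vanishing on all maps whose image has fewer than $s$ elements. The successive quotients are sums of $\binom ls$ copies of $\Sigma_s$, for $1\leq s\leq l$. By induction on $l$, the module $\Sigma_l$ is good. Finally, $(\Sigma_l\otimes U)^{S_l}$ is a direct summand of a finite sum of copies of $\Sigma_l$.
\end{proof}
\noindent
Let $\xi_\alpha\in H_*(\fg)$ be the class corresponding to $e_\alpha$ under the isomorphism $\varepsilon\colon H_*(\fg)\to\bigwedge P$, so that $\phi_\beta(\xi_\alpha)=\delta_{\alpha\beta}$. The map $M\to\underline{M(1)}$ induces maps
\[
\pi\colon H_*(\fg;M)\to H_{>0}(\fg)\otimes H^*(M(1)),\qquad
\pi\colon HC_*(M)\to HC_*(\CC)\otimes H^*(M(1)),
\]
which satisfy $\pi\circ\tr_\rho=(\tr_\rho\otimes1)\circ\pi$.

\begin{proposition}\label{primitive}
If $M$ is good and $\omega\in H^j(M(1))$, then there is a primitive class $y\in H_{\deg\phi_\alpha-j}(\fg;M)$ with $\pi(y)=\xi_\alpha\otimes\omega$.
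\end{proposition}
\begin{proof}
Let $y$ be the class for which $\varepsilon(y)=e_\alpha\otimes\omega$, an element of the summand $s=1$. Naturality of $\varepsilon$ in $M$ gives $\pi(y)=\xi_\alpha\otimes\omega$.

On $\fg\oplus\fg$ we use the pullbacks of the $\phi_\beta$ along the two projections, so that $P$ is replaced by $P\oplus P$. Then $\varepsilon$ intertwines $\Delta,\iota_1,\iota_2$ with the maps induced by the diagonal and the two inclusions $P\to P\oplus P$. On the summand $s=1$, the first of these is the sum of the other two. Hence $\varepsilon$ kills $\Delta_*y-\iota_{1*}y-\iota_{2*}y$, and this class is zero because $M$ is good.
\end{proof}

\section{Completing Along the Diagonals}\label{sec3}
\noindent
The module $A^\otimes$ is usually not good. We now construct a good complex whose degree zero term agrees with $A^\otimes$ on all sets up to a prescribed size.
\para
Let $Z$ be a reduced closed subscheme of a smooth affine $\CC$-scheme $Y$. Let $T^{p,q}=T^{p,q}(Y,Z)$ be the completion of the module of $p$-forms on $Y^{q+1}$ along the diagonally embedded copy of $Z$. These spaces are cosimplicial in $q$, so they form a double complex, whose total complex we call $T$. It has quotient complexes
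\[
T^{\leq i}=T/T^{>i,\bullet},\qquad I=T^{0,\bullet}=T^{\leq 0},\qquad D=T^{\bullet,0}.
\]
Hartshorne's comparison theorem (Theorem IV.1.1 of \cite{Har}) says that the natural maps $\widehat\Omega_Y^\bullet\to\widehat\Omega_{Y^{\mathrm{an}}}^\bullet\leftarrow\CC_{Z^{\mathrm{an}}}$, with completions taken along $Z$, induce isomorphisms on hypercohomology. Since $Y$ is affine, the hypercohomology of the first complex is computed by $D$. Using Godement resolutions, we obtain a chain of quasi-isomorphisms between $D$ and $R\Gamma(Z^{\mathrm{an}},\CC)$ which is functorial in the pair $(Y,Z)$. The next statement goes back to Grothendieck. We follow the argument of Bhatt and de Jong \cite{BdJ}.

\begin{proposition}\label{derham}
The maps $T\to D$ and $T\to T^{\leq i}\to I$ are quasi-isomorphisms.
\end{proposition}
\begin{proof}
By the comparison theorem for $(Y^{q+1},Z)$, each $T^{\bullet,q}$ has cohomology $H^*(Z^{\mathrm{an}},\CC)$, and every coface map induces the identity on it. The alternating sums of the coface maps are therefore $0,1,0,1,\ldots$, which proves the claim about $T\to D$.

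For the other maps it suffices to show that $T^{p,\bullet}$ is acyclic when $p>0$. Suppose first that $\Omega^1_Y$ has a basis consisting of exact forms, and let $V^q$ be the $\CC$-span of their pullbacks along the $q+1$ projections. Then $T^{p,\bullet}=T^{0,\bullet}\otimes\bigwedge^pV^\bullet$ as cosimplicial vector spaces. The normalised complex of $V^\bullet$ is concentrated in degrees $0$ and $1$, and its differential is an isomorphism. By the Eilenberg--Zilber theorem, $T^{0,\bullet}\otimes(V^\bullet)^{\otimes p}$ is acyclic, and so is its direct summand $T^{p,\bullet}$.

In general, cover $Y$ by finitely many affine open sets having such bases. Each $T^{p,q}$ is the space of sections of a coherent sheaf on an affine formal scheme with underlying space $Z$. So the \v{C}ech complex of the cover is a finite resolution of $T^{p,\bullet}$ by acyclic complexes.
\end{proof}
\noindent
Now let $A$ be a smooth $\CC$-algebra and $X=\operatorname{Spec}A$. For $S\in\cF$, let $X^S_l\subseteq X^S$ be the closed set of tuples having at most $l$ distinct entries. A map $S\to S'$ induces a map $X^{S'}\to X^S$ carrying $X_l^{S'}$ into $X_l^S$. Applying the above constructions to the pairs $(X^S,X_l^S)$, we obtain complexes of $\cF$-modules $T_l$, $T_l^{\leq i}$, $I_l$ and $D_l$.

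\begin{proposition}\label{good}
The complex $I_l$ is good.
\end{proposition}
\begin{proof}
In this proof all spaces have the analytic topology. By Proposition \ref{derham} and the comparison theorem, $I_l$ is quasi-isomorphic to the complex of $\cF$-modules $K_l\colon S\mapsto R\Gamma(X_l^S,\CC)$. We have $K_0=0$. Up to a shift, the cohomology modules of the cone of $K_l\to K_{l-1}$ are
\[
\mathcal{H}^q\colon S\mapsto H^q(X_l^S,X_{l-1}^S;\CC).
\]
By induction on $l$, it is enough to show that these are good and almost all zero.

Put $U^q=\mathcal{H}^q(l)=H^q(X^l,X^l_{l-1};\CC)$. This is a finite dimensional representation of $S_l$, and it is zero for large $q$. A class $c\in\mathcal{H}^q(S)$ defines a $U^q$-valued function $g\mapsto g_*c$ on the set of maps $g\colon S\to[l]$. If $g$ is not surjective then the corresponding map $X^l\to X^S$ lands in $X_{l-1}^S$, so $g_*c=0$. We thus have a map of $\cF$-modules
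\[
\mathcal{H}^q\longrightarrow(\Sigma_l\otimes U^q)^{S_l}.
\]
On the set $S$, it is the pullback in relative cohomology along the finite map
\[
\bigl(\Surj(S,[l])\times X^l\bigr)/S_l\longrightarrow X_l^S,\qquad (g,x)\mapsto x\circ g.
\]
The preimage of $X_{l-1}^S$ is the locus where $x\in X^l_{l-1}$, and a tuple with exactly $l$ distinct entries has exactly one preimage. So this proper map is a homeomorphism over the complement of $X_{l-1}^S$, and it induces an isomorphism on relative cohomology. Proposition \ref{kunneth} now shows that $\mathcal{H}^q$ is good.
\end{proof}
\noindent
Fix $n\geq1$ and take $l=n+1$. We drop the subscript $l$ from the notation. Projection to degree zero is a map of complexes $I\to I^0$. If $|S|\leq n+1$ then $X_l^S=X^S$, so the map $A^\otimes\to I^0$ is an isomorphism on $S$. The groups $H_n(\fg;M)$ and $HC_{n-1}(M)$ of a module $M$ involve only such sets. We therefore have maps
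\[
\kappa\colon H_n(\fg;I)\to H_n(\fg\otimes A),\qquad \kappa\colon HC_{n-1}(I)\to HC_{n-1}(A).
\]
They commute with $\tr_\rho$. The first is natural in $\fg$, so it preserves primitive classes. Also, $D(1)=\Omega_A^\bullet$, so Proposition \ref{derham} identifies the cohomology of $I(1)$, and of each $T^{\leq i}(1)$, with $H^*_{\dR}(A)$.
\para
To compute $\kappa$ we recall how Equation \ref{smooth} arises (Sections 2.3, 3.4 and 4.6 of \cite{Lod}). For a commutative algebra $R$, the map
\[
\mu\colon R^{\otimes(p+1)}\to\Omega_R^p,\qquad r_0\otimes\cdots\otimes r_p\mapsto\frac1{p!}\,r_0\,dr_1\cdots dr_p
\]
satisfies $\mu b=0$ and $\mu B=d\mu$. Applying it to the summands of $\cB(R^\otimes)$ with $s+p=i$ gives a chain map $\mu_i\colon\cB(R^\otimes)\to\Omega_R^{\leq i}$, where $\Omega_R^p$ is placed in degree $2i-p$. For smooth $R$, it induces the projection onto $HC^{(i)}$ in Equation \ref{smooth}. In particular, $\mu_m\colon HC_{2m}(\CC)\to\CC$ is an isomorphism.

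\begin{proposition}\label{image}
Let $m<n-1$, let $\omega\in H^{2m-n+1}_{\dR}(A)=HC_{n-1}^{(m)}(A)$, and let $u\in HC_{2m}(\CC)$. If $z\in HC_{n-1}(I)$ satisfies $\pi(z)=u\otimes\omega$, then $\kappa(z)=\mu_m(u)\,\omega$.
\end{proposition}
\begin{proof}
Let $R=A^{\otimes(q+1)}$. Then $I^q(p+1)$ is the completion of $R^{\otimes(p+1)}$ at an ideal $\mathfrak{a}$, and $T^{p,q}(1)$ is the completion of $\Omega_R^p$ at the ideal $\mathfrak{b}$ of the diagonal $X\subseteq X^{q+1}$. Multiplication carries $\mathfrak{a}$ into $\mathfrak{b}$, so the Leibniz rule gives $\mu(\mathfrak{a}^{e+p})\subseteq\mathfrak{b}^e\Omega_R^p$ for all $e$. Hence $\mu$ extends to the completions. By continuity, the extension satisfies the same identities and commutes with the coface maps. We obtain chain maps
\[
\widehat\mu_i\colon\cB(I)\longrightarrow T^{\leq i}(1).
\]
The composite of $\widehat\mu_i$ with the quasi-isomorphism $T^{\leq i}(1)\to I(1)$ is the projection onto the summand with $s=i$ and $p=0$. It therefore factors as
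\[
\cB(I)\longrightarrow\cB\bigl(\underline{I(1)}\bigr)=\cB(\underline{\CC})\otimes I(1)\xrightarrow{\ \mu_i\otimes1\ }I(1).
\]
So $\widehat\mu_i(z)$, viewed in $H^*(T^{\leq i}(1))=H_{\dR}^*(A)$, equals $\mu_m(u)\omega$ if $i=m$, and is zero otherwise.

On the other hand, the projection $T^{\leq i}(1)\to\Omega_A^{\leq i}$ onto the terms with $q=0$ sends $\widehat\mu_i(z)$ to $\mu_i(\kappa(z))$. Its composite with $T(1)\to T^{\leq i}(1)$ factors through $D(1)=\Omega_A^\bullet$, so on cohomology it is the natural map $H_{\dR}^*(A)\to H^*(\Omega_A^{\leq i})$. This determines every Hodge component of $\kappa(z)$, and gives the result.
\end{proof}

\section{Lifting Cyclic Homology to $H_*(\fg\otimes A)$}\label{sec4}
\noindent
The previous two sections account for the de Rham summands of Equation \ref{smooth}. For the remaining summand we use explicit cycles, which will be needed again in Section \ref{sec6}.

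\begin{proposition}\label{abelian}
Let $\fh\subseteq\fg$ be a subalgebra and let $\Gamma$ be a group of inner automorphisms of $\fg$ preserving $\fh$. Let $a_1,\ldots,a_n$ be elements of a commutative algebra $A$. Assume that $\fh$ is abelian, or that $a_sa_{s'}=0$ for all $s\neq s'$. Define a linear map $c\colon\fh^{\otimes n}\to H_n(\fg\otimes A)$ by
\[
c(x_1\otimes\cdots\otimes x_n)=[(x_1\otimes a_1)\wedge\cdots\wedge(x_n\otimes a_n)].
\]
Suppose that $w\in\fh^{\otimes n}$ is killed by $f\otimes f'$ whenever $[n]=L\sqcup L'$ with $L,L'$ nonempty, and $f,f'$ are $\Gamma$-invariant linear forms on $\fh^{\otimes L},\fh^{\otimes L'}$. Then $c(w)$ is primitive.
\end{proposition}
\begin{proof}
The elements $x_s\otimes a_s$ commute, so the wedge product of any subset of them is a cycle. Thus $c$ is defined, as are the analogous maps $c_L\colon\fh^{\otimes L}\to H_{|L|}(\fg\otimes A)$. The subalgebra $\fg\otimes1$ acts locally finitely on chains and by zero on homology. So inner automorphisms of $\fg$ act trivially on homology, and each $c_L$ is $\Gamma$-invariant. The reduced coproduct of $c(w)$ is $\sum\pm(c_L\otimes c_{L'})(w)$, and every term is zero by hypothesis.
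\end{proof}
\noindent
Let $\fg$ be reductive, with exponents $m_1,\ldots,m_\ell$. The invariant polynomials on $\fg$ are spanned by functions of the form $\Tr(\rho(x)^n)$. We may therefore choose representations $\rho_\alpha$ such that the polynomials $\Phi_\alpha(x)=\Tr(\rho_\alpha(x)^{m_\alpha+1})$ freely generate the ring of invariants. Let $\phi_\alpha$ be the cocycle of degree $2m_\alpha+1$ obtained from Equation \ref{trace} by taking $\rho=\rho_\alpha$ and $A=\CC$. It corresponds to a nonzero multiple of $\Phi_\alpha$ under transgression. By the theorem of Cartan and Chevalley, the $\phi_\alpha$ freely generate $H^*(\fg)$ as an exterior algebra (see Chapters V and VI of \cite{GHV}). For $\fg=\gl_r$ the exponents are $0,1,\ldots,r-1$, and we take every $\rho_\alpha$ to be the defining representation.

\begin{theorem}\label{lifting}
Let $\fg$ be a complex reductive Lie algebra and let $A$ be a smooth $\CC$-algebra. For every $n\geq1$, the map
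\[
\Prim H_n(\fg\otimes A)\longrightarrow\bigoplus_{\beta=1}^{\ell}HC_{n-1}^{(m_\beta)}(A),\qquad
y\mapsto\bigl(\tr_{\rho_\beta}(y)^{(m_\beta)}\bigr)_\beta
\]
is surjective.
\end{theorem}
\begin{proof}
Fix $\alpha$, put $m=m_\alpha$, and let $\omega$ run over a spanning set of $HC^{(m)}_{n-1}(A)$. It is enough to find a primitive class $y$ such that each $\tr_{\rho_\beta}(y)$ is a scalar multiple of $\omega$, where among the $\beta$ with $m_\beta=m$ the scalar is nonzero exactly for $\beta=\alpha$. If $m>n-1$ there is nothing to prove.

Suppose that $m<n-1$, so that $\omega\in H_{\dR}^{2m-n+1}(A)$. By Propositions \ref{primitive} and \ref{good}, there is a primitive class $\tilde y\in H_n(\fg;I)$ with $\pi(\tilde y)=\xi_\alpha\otimes\omega$. Then $y=\kappa(\tilde y)$ is primitive. Proposition \ref{image}, applied to $z=\tr_{\rho_\beta}(\tilde y)$, gives
\[
\tr_{\rho_\beta}(y)=\mu_m\bigl(\tr_{\rho_\beta}(\xi_\alpha)\bigr)\,\omega.
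\]
If $m_\beta=m$, then $\tr_{\rho_\beta}(\xi_\alpha)$ is $\phi_\beta(\xi_\alpha)=\delta_{\alpha\beta}$ times the generator $1^{\otimes(2m+1)}$ of $HC_{2m}(\CC)$, as required.

Now suppose that $m=n-1$. We may take $\omega=a_1\,da_2\cdots da_n$. Let $\fh$ be a Cartan subalgebra, and let $\Gamma$ be the group of inner automorphisms preserving it, which acts on $\fh$ through the Weyl group $W$. By Chevalley's restriction theorem, the $\Phi_\beta$ freely generate $\CC[\fh]^W$. Symmetric tensors in $\fh^{\otimes n}$ are dual to polynomials of degree $n$, by evaluating polarisations. So there is a symmetric tensor $w$ which pairs to $\delta_{\alpha\beta}$ with each $\Phi_\beta$ of degree $n$, and to zero with every product of two $W$-invariants of positive degree. By Proposition \ref{abelian}, $y=c(w)$ is primitive. As $\fh$ is abelian, the traces in Equation \ref{trace} do not depend on $\sigma$, and so $\tr_\rho(y)$ is the class of
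\[
\bigl\langle w,\Tr(\rho(x)^n)\bigr\rangle\sum_{\sigma(1)=1}\sgn(\sigma)\,a_1\otimes a_{\sigma(2)}\otimes\cdots\otimes a_{\sigma(n)}.
\]
The sum is a Hochschild cycle which $\mu$ sends to $\omega$, so its class in $HC_{n-1}(A)$ is $\omega$.
\end{proof}

\section{Determining the Rank Filtration}\label{sec5}
\noindent
We return to an arbitrary field $k$ of characteristic zero. Let $\sh^j_n$ be the operator on $A^{\otimes n}$ which sums over all ways to cut a tensor into $j$ consecutive (possibly empty) blocks and shuffle the blocks together, with signs. Let $N=1+t+\cdots+t^{n-1}$. We need two facts from Section 4.6 of \cite{Lod}. Firstly, the commutation rule between the $\lambda$-operations and Connes' operator $B$ says that
\begin{equation}\label{shuffle}
\sh_n^j\circ N=j\,N\circ(1\otimes\sh_{n-1}^j).
\end{equation}
Secondly, $1\otimes\sh_{n-1}^j$ descends to Connes' complex and acts on $HC_{n-1}^{(i)}(A)$ by the scalar $j^i$. The relation between these operators and representations of $\gl_r$, on which the next proof rests, is due to Loday and Procesi \cite{LP}.

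\begin{proposition}\label{upper}
For every commutative $k$-algebra $A$, we have $F_rHC_{n-1}(A)\subseteq\bigoplus_{i<r}HC_{n-1}^{(i)}(A)$.
\end{proposition}
\begin{proof}
Consider a class in $H_n(\gl_r(A))$ whose image in $H_n(\gl(A))$ is primitive. Homology commutes with filtered colimits, so its image $y\in H_n(\gl_s(A))$ is primitive for some $s>r$. We identify the Grothendieck ring of polynomial representations of $GL_s$ with the ring of symmetric polynomials in $z_1,\ldots,z_s$. Then $\theta(\rho)=\tr_\rho(y)$ extends additively to this ring, and $\theta(1)=0$. Since $\rho\otimes\rho'=(\rho\boxtimes\rho')\circ\Delta$ and $y$ is primitive,
\[
\theta(\rho\otimes\rho')=\dim(\rho')\,\theta(\rho)+\dim(\rho)\,\theta(\rho').
\]
So $\theta$ kills any product of two elements of virtual dimension zero.

We next evaluate $\theta$ on the power sum $p_j$, whose character is $g\mapsto\Tr(g^j)$. The trace of $x_1\cdots x_n$ in this virtual representation is the coefficient of $h_1\cdots h_n$ in
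\[
\Tr\bigl(((1+h_1x_1)\cdots(1+h_nx_n))^j\bigr).
\]
This is the sum, over all maps $f\colon[n]\to[j]$, of the trace of the product obtained by listing $f^{-1}(1),\ldots,f^{-1}(j)$, each in increasing order. Let $v\in A^{\otimes n}$ be the right side of Equation \ref{trace} for the defining representation. Reindexing the sum over $\sigma$ shows that the right side for $p_j$ is $\sh_n^j(v)$. As $tv=v$, Equation \ref{shuffle} gives
\[
\sh_n^j(v)=\tfrac1n\sh_n^j(Nv)=\tfrac jn\,N(1\otimes\sh_{n-1}^j)(v),
\]
which equals $j(1\otimes\sh_{n-1}^j)(v)$ in Connes' complex. Hence $\theta(p_j)=\sum_ij^{i+1}\tr(y)^{(i)}$.

The elementary symmetric polynomial of degree $r+1$ in $z_1-1,\ldots,z_s-1$ restricts to zero on $GL_r$, so $\theta$ kills it. By Newton's identities, $\theta$ also kills $p_{r+1}(z_1-1,\ldots,z_s-1)$. Expanding this by the binomial theorem, we find that for each $i$,
\[
\Bigl(\sum_{j=0}^{r+1}(-1)^{r+1-j}\binom{r+1}{j}j^{i+1}\Bigr)\tr(y)^{(i)}=0.
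\]
The coefficient counts the surjections $[i+1]\to[r+1]$, so it is nonzero when $i\geq r$.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero and let $A$ be a smooth $k$-algebra, or more generally a regular Noetherian $k$-algebra. For all $r,n\geq1$,
\[
\tr\bigl(\Prim H_n(\gl_r(A))\bigr)=F_rHC_{n-1}(A)=\bigoplus_{i<r}HC_{n-1}^{(i)}(A).
\]
\end{theorem}
\begin{proof}
The first space is contained in the second by definition, and the second in the third by Proposition \ref{upper}. So it suffices to show that the map
\[
\Prim H_n(\gl_r(A))\to\bigoplus_{i<r}HC_{n-1}^{(i)}(A)
\]
is surjective. For smooth $\CC$-algebras this is Theorem \ref{lifting}. The map commutes with extension of the ground field. A smooth $k$-algebra is obtained from a smooth algebra over a finitely generated subfield of $k$, and such a subfield embeds in $\CC$. This proves the smooth case. By Popescu's theorem \cite{Pop}, a regular Noetherian algebra over a field of characteristic zero is a filtered colimit of smooth ones, and surjectivity passes to filtered colimits.
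\end{proof}
\noindent
In particular, for smooth $A$ and $j<i$, a nonzero class in $H^j_{\dR}(A)=HC_{2i-j}^{(i)}(A)$ lies in $F_{i+1}$ and not in $F_i$. The stability theorem alone places it only in $F_{2i-j+1}$.

\section{Application to Singular Algebras}\label{sec6}
\noindent
Proposition \ref{abelian} also applies to algebras with a square-zero ideal, and there it relates the rank filtration to the invariant theory of matrices. Let $\nu(r)$ be the least integer such that the identity $x^r=0$ implies $x_1\cdots x_{\nu(r)}=0$ in associative algebras without unit in characteristic zero. Razmyslov and Procesi showed that the function $\Tr(x_1\cdots x_n)$ on $r\times r$ matrices is a linear combination of products of shorter traces if and only if $n>\nu(r)$. Kuzmin and Razmyslov, respectively, proved the bounds
\[
\frac{r(r+1)}2\leq\nu(r)\leq r^2.
\]
See Chapters 5 and 6 of Part A of \cite{DF} for these results. Let $A_n=k[v_1,\ldots,v_n]/(v_1,\ldots,v_n)^2$. All the homology groups above inherit a $\mathbb{Z}^n$-grading from $A_n$, and we call the component of degree $(1,\ldots,1)$ \emph{multilinear}.

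\begin{theorem}\label{singular}
The multilinear part of $F_rHC_{n-1}(A_n)$ is nonzero if and only if $n\leq\nu(r)$. In particular, $F_rHC_{n-1}(A_n)\neq0$ for $1\leq n\leq r(r+1)/2$.
\end{theorem}
\begin{proof}
Everything is defined over $\mathbb{Q}$, so we may take $k=\CC$. For a tensor $v=v_{s_1}\otimes\cdots\otimes v_{s_j}$ with distinct indices, we have $b(v)=0$ and $b(1\otimes v)=(1-t)v$. In this multidegree, $C_j^\lambda$ is spanned by the tensors $1\otimes v'$, with $v'$ a rearrangement of $v$. So taking the coefficient of the class of $v$ is a cocycle on Connes' complex. Composing it with $\tr$ gives a cocycle $\tau_{s_1\ldots s_j}$ on $\gl(A_n)$. It also follows that the tensors $v_1\otimes v_{\sigma(2)}\otimes\cdots\otimes v_{\sigma(n)}$, with $\sigma(1)=1$, form a basis of the multilinear part of $HC_{n-1}(A_n)$.

We use Proposition \ref{abelian} with $\fh=\fg=\gl_r$, with $\Gamma$ the group of all conjugations, and with $a_s=v_s$. Every multilinear class in $H_n(\gl_r(A_n))$ has the form $c(w)$. Consider a cup product of cocycles $\tau_{s_1\ldots s_j}$ whose index sets partition $[n]$. Up to sign, its value on $c(w)$ is the value on $w$ of the corresponding product of the traces $\Tr(x_{s_1}\cdots x_{s_j})$.

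If $n\leq\nu(r)$, we may choose $w$ so that every multilinear product of two or more traces vanishes on it, while $\Tr(x_1\cdots x_n)$ does not. By the first fundamental theorem of invariant theory, the conjugation-invariant multilinear forms on $\gl_r$ are spanned by products of traces. So $c(w)$ is primitive by Proposition \ref{abelian}, and $\tr(c(w))\neq0$.

Conversely, suppose that $n>\nu(r)$ and that $c(w)$ has primitive image in $H_n(\gl(A_n))$. Cup products of classes of positive degree vanish on primitive classes, so every multilinear product of two or more traces vanishes on $w$. Then so does every trace of length $n$, and $\tr(c(w))=0$.
\end{proof}
\noindent
For example, $F_3HC_5(A_6)\neq0$, and no vanishing range which is linear in $r$ can hold for all commutative algebras. The theorem also shows that the regularity hypothesis in Theorem \ref{main} cannot simply be removed. Indeed, for $n\geq2$ the multilinear part of $HC_{n-1}^{(1)}(A_n)$ is the image of the first Eulerian idempotent in the regular representation of $S_{n-1}$, so it is nonzero. For $n>r^2$ it meets $F_rHC_{n-1}(A_n)$ only in zero.

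\end{document}
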